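# Liouville fillings of flexibly fillable contact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be the contact boundary of a flexible Weinstein domain $W$. We prove that every Liouville filling of $Y$ has vanishing symplectic homology and the same integral cohomology ring as $W$. No assumption is made on Chern classes or fundamental groups. When $Y$ is a simply-connected 5-manifold, all its Liouville fillings are diffeomorphic and its flexible filling is unique up to Weinstein deformation.

## 1. Introduction

Some contact manifolds determine the topology of their symplectic fillings. The first example in high dimensions is the standard sphere, whose Liouville fillings are balls by the Eliashberg–Floer–McDuff theorem [Mc]. Oancea–Viterbo [OV] and Barth–Geiges–Zehmisch [BGZ] obtained extensions to boundaries of subcritical Weinstein domains. Lazarev [La] went beyond the subcritical case: if $c_1(\xi)=0$, then all *flexible* fillings of $(Y,\xi)$ have isomorphic cohomology groups. He asked whether the same holds for all Liouville fillings [La, Problem 1], and whether the flexible filling is unique [La, Problem 2]; see also [El].

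The strongest results since then are due to Zhou [Z1–Z4]. Suppose that $Y^{2n-1}$ has a flexible filling $W$ and that $c_1(\xi)$ is torsion. Then every Liouville filling $X$ *with torsion $c_1(X)$* has vanishing symplectic homology and the cohomology groups and intersection form of $W$. There are also partial results on the real cohomology ring [Z3]. In [Z4, Theorem 1.4], the cohomology is determined without the condition on $c_1(X)$ in two cases:

- the intersection form of $W$ vanishes;
- $n$ is even, $b_1(W)=0$, and the form has rank one.

That theorem also gives $SH(X)=0$ for all even $n$. All of these statements need $c_1(\xi)$ to be torsion.

### 1.1. Cohomology of fillings

Our main theorem removes every one of these hypotheses and answers Lazarev's first question.

**Theorem 1.1.** *Let $W^{2n}$, $n\ge3$, be a flexible Weinstein domain and let $X$ be any Liouville filling of $(Y,\xi)=\partial W$.*

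1. *$SH(X;\mathbb Z)=0$.*
2. *The map $\pi_1(Y)\to\pi_1(X)$ is surjective and its kernel is perfect.*
3. *Let $M$ be a local system on $X$, viewed also on $W$ through $\pi_1(W)\cong\pi_1(Y)\to\pi_1(X)$. There is a graded isomorphism $H^*(W;M)\cong H^*(X;M)$ that commutes with restriction to $Y$. For $M=\mathbb Z$ it is an isomorphism of rings.*

In particular, $H^2(X)\to H^2(Y)$ is injective, so $c_1(X)$ is torsion whenever $c_1(\xi)$ is. Zhou's theorem on intersection forms [Z4, Theorem 1.1] therefore holds for all Liouville fillings of such $Y$.

### 1.2. Diffeomorphism type and exotic contact structures

The conjecture behind these results is that $X$ is diffeomorphic to $W$; see [Z2]. We do not prove this in general. We do prove it for all simply-connected examples in the lowest dimension where flexibility is defined.

**Theorem 1.2.** *Let $(Y^5,\xi)$ be simply-connected with a flexible filling $W$. Then every Liouville filling of $Y$ is almost symplectomorphic, and in particular diffeomorphic, to $W$. Every flexible filling is Weinstein deformation equivalent to $W$.*

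The next corollary extends results of [La, §1.1] and [Z2, Z4].

**Corollary 1.3.** *In Theorem 1.1, suppose that $W$ is smoothly displaceable in its completion. Suppose also that $X$ is Weinstein or that $\pi_1(Y)$ has no non-trivial perfect normal subgroup. Then $X$ is diffeomorphic to the union of $W$ and an h-cobordism.*

Lazarev's construction of exotic contact structures also loses its hypothesis on $c_1$.

**Corollary 1.4.** *An almost contact manifold of dimension at least 5 with an almost Weinstein filling carries infinitely many non-contactomorphic, flexibly fillable contact structures in its almost contact class.*

The proof of Theorem 1.1 has three steps.

1. We construct contact forms for which $\det\xi$ is so nearly flat that the relevant Floer trajectories in the symplectization have Chern number zero. This replaces the assumption $c_1(\xi)=0$.
2. The resulting grading is only a filtration on the Floer complex of $X$, as in [Z4]. We control the lower order terms using the V-shaped Hamiltonians of [CFO]. Rabinowitz Floer homology was applied to other filling problems in [Z5], and covering spaces in [Z2, Sh].
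3. The second step cannot distinguish $H^n(X)$ from $H^{n+2k}(X)$. We recover the integer grading from Seidel's Cartan homotopy formula [Se].

Section 2 collects background. Sections 3 and 4 construct the contact forms and the filtered complexes. Theorem 1.1 is proved in Section 5 and its applications in Section 6. Section 7 lists what remains open.

## 2. Background

### 2.1. Floer homology and capacities

We use the conventions of [La, CO]. The action is $\int\lambda-\int H$, inputs are at $s=+\infty$, and the differential decreases action. We write $r$ for the coordinate on the symplectization $(0,\infty)\times Y\subset\widehat X$, so that $X=\{r\le1\}$.

Let $HF(a)$ be the Floer homology of a Hamiltonian of slope $a\in\mathbb R$ at infinity. Thus $HF(0^+)=H^*(X)$ and $HF(0^-)=H^*(X,Y)$.

The *capacity* $c(X)$ is the infimum of the $a>0$ for which the unit dies in $HF(a;\mathbb Z)$. It scales linearly with $\lambda$ and is monotone under exact embeddings. It is finite for flexible domains [BEE, MS]. The pair-of-pants product gives, with any local coefficients,

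$$HF(a)\to HF(b)\ \text{ vanishes if }\ b-a>c(X).\tag{2.1}$$

For compactly supported $H$ on $\widehat X$, let $\sigma(H)$ be the spectral invariant of the unit [FS]. It is non-increasing in $H$ and subadditive under composition. For an open set $S$, let $\sigma(S)$ be its supremum over $H$ supported in $S$. Then $\sigma(S)$ is at most twice the displacement energy of $S$. For a star-shaped domain $\Omega\subset\widehat X$,

$$\sigma(\operatorname{int}\Omega)=c(\Omega).\tag{2.2}$$

The inequality $\le$ is in [BK]. To see the equality, use the cofinal radial Hamiltonians that rise from $-k$ to $0$ in a thin collar of $\partial\Omega$. For $0<a<k$, their orbits of action greater than $a$ are those of the Hamiltonian that continues linearly once its slope has come back down to $a$, up to an error vanishing with the width of the collar. The quotient complex thus computes $HF(a)$. So the unit is represented below $a$ exactly when it dies in $HF(a)$.

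### 2.2. Loose Legendrians and surgery

We use the following h-principles [Mu, CE].

- A subcritical domain is deformation equivalent to a product $V\times D^2$.
- A formal Legendrian is formally isotopic to a genuine Legendrian inside any neighborhood.
- Almost symplectomorphic flexible domains are Weinstein deformation equivalent.

We also use two results on Reeb dynamics.

**(L)** [La, §5.3, Lemma 6.1, and its proof in §9]. Let $\Lambda_0\subset(Y,\alpha)$ be a generic Legendrian with a standard jet neighborhood. Let $\Lambda_1$ be loose and formally isotopic to $\Lambda_0$ inside the neighborhood of a quarter of that size. For any $D$, there is a contactomorphism $\psi$ that is supported in the jet neighborhood, is contact isotopic to the identity, and satisfies $\psi^*\alpha<4\alpha$, with the following property. Every Reeb chord of $\psi(\Lambda_1)$ of length at most $D$ is non-degenerate, and is either an arbitrarily short chord of degree at least 1 or a chord of $\Lambda_0$ whose degree has been made arbitrarily large.

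**(S)** [BEE], [La, §5.2]. Attach a sufficiently thin handle along a generic Legendrian sphere. The new Reeb orbits of period at most $D$ are non-degenerate and correspond to cyclic words of chords $c_1\cdots c_k$. Such an orbit lies near the chords and the handle, its period is close to their total length, and its Conley–Zehnder index is $\sum|c_i|$.

The proofs of (L) and (S) take place near the Legendrian and its chords of length at most $D$, so $\det\xi$ need only be trivialized there. For a link of spheres, one performs both constructions in disjoint neighborhoods of the components.

## 3. Almost flat contact forms

### 3.1. Definition and construction

Let $\alpha=\lambda|_Y$ have Reeb field $R$. Norms are taken in the metric of a compatible almost complex structure $J$ on $W$ that is cylindrical near $Y$.

**Definition 3.1.** We call $(W,\lambda)$ *$(\epsilon,D)$-flat* if there are such a $J$, an open set $O\subset Y$, and a unitary connection on $\det TW$ with a parallel trivialization over $O$, satisfying the following. Write $\rho$ for the Chern form and $\beta=\iota_R(\rho|_Y)$.

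- **(F1)** Every Reeb orbit $\gamma$ of period $T\le D$ is non-degenerate, lies in $O$, and has $\mu_{CZ}(\gamma)\ge\max(1,T)$ in this trivialization.
- **(F2)** $|\rho|\le\epsilon$ and $D|\beta|\le\epsilon$.
- **(F3)** For every loop $y$ in $Y$ and every function $\theta$ on $S^1$ of constant sign with $\int|\theta|\le D$,
$$\max_y|\beta|\cdot\int|\theta|\ \le\ \epsilon\int|\dot y-\theta R|.$$

**Proposition 3.2.** *Let $W$ be flexible. For every $\epsilon>0$ there is a constant $c_\epsilon$ such that, for every $D$, the domain $W$ is deformation equivalent to an $(\epsilon,D)$-flat domain of capacity at most $c_\epsilon$.*

*Proof.* **Step 1: the model.** Present $W$ as $V\times D^2$ with $n$-handles attached along a link $\Lambda$. The boundary of $V\times D^2$ is the double of $V\times I$. By general position, we can therefore smoothly isotope $\Lambda$ into $V\times S^1$.

Choose a Morse Lyapunov function $\phi\ge0$ on $\widehat V$ that equals the cylindrical coordinate at infinity. Write $p$ for the projection to $\widehat V$. Generically, $p|_\Lambda$ is an immersion with transverse double points and misses the critical points of $\phi$. Since $\Lambda$ is formally Legendrian, $c_1(V)$ vanishes on its components. Hence $\det TV$ is trivial on a neighborhood $U$ of $p(\Lambda)\cup\operatorname{Crit}\phi$. Fix a neighborhood $U'\Subset U$ of $p(\Lambda)$ that misses $\operatorname{Crit}\phi$.

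Choose a connection on $\det T\widehat V$ that is trivial over $U$ and is pulled back from $\partial V$ at infinity. Let $\rho_V$ be its Chern form. Give $\widehat V$ the conical metric of an almost complex structure that is cylindrical at infinity, and let $Z$ be the Liouville field.

Multiplying $\lambda_V$ by a large constant $K$ makes $|\rho_V|$ and $|\iota_Z\rho_V|$ smaller than any prescribed $\epsilon_1$. The constant $C_0$ in the bound $|Z||d\phi|\le C_0(1+\phi)$ does not depend on $K$. We fix $K$ in Step 3.

For this Liouville form, replace $\Lambda$ by a formally isotopic Legendrian $\Lambda_0\subset U'\times S^1$, where $S^1=\{\pi|w|^2=1\}$. Choose $\Lambda_1$ loose and formally isotopic to $\Lambda_0$ in a very small jet neighborhood. For small $\delta>0$, set
$$W_\delta=\{\pi|w|^2+\delta\phi\le1\}\subset\widehat V\times\mathbb C.$$
The Liouville flow carries $\Lambda_0$ and $\Lambda_1$ to $\partial W_\delta$. The contact forms $\alpha_\delta$ converge smoothly near them as $\delta\to0$.

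Given $D$, take $\delta$ small, perturb $\Lambda_0$ slightly to be generic, and apply (L) to $\alpha_\delta$. Arrange that every chord of $\psi(\Lambda_1)$ of length $l\le D$ has degree at least $\max(1,2l)$. Let $W'$ be $W_\delta$ with thin handles attached along $\psi(\Lambda_1)$. By the h-principle, $W'$ is deformation equivalent to $W$.

Pull back the connection by $p$ and extend it trivially over the handles. Let $O$ be the part of $\partial W'$ that lies over $U$ or in the handles.

**Step 2: Reeb orbits.** On $\partial W_\delta$,
$$dp(R)=\frac{\delta X_\phi}{1+\delta(Z\phi-\phi)},\qquad |dp(R)|=O(\sqrt\delta).\tag{3.1}$$
The non-constant orbits of $X_\phi$ have periods bounded below. So for small $\delta$, the Reeb orbits of period at most $D$ are covers of the circles over critical points of $\phi$. The $k$-fold cover over a critical point of index $i\le n-1$ is non-degenerate, has period at most $k$, and has index $2k+n-1-i$.

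By (3.1), chords of length at most $D$ stay over $U$. Now (S) gives (F1).

**Step 3: curvature.** Let $J_0$ be the product almost complex structure. Transport $J_0$ from the complex tangencies of $\partial W_\delta$ to $\xi$ by projection along $R$. This defines a cylindrical $J$.

The projection sends $\zeta$ to $\zeta-\lambda(\zeta)R$, and $|\lambda||dp(R)|$ is bounded in terms of $C_0$. So $|dp|\le C_1$ on $\partial W_\delta$, where $C_1$ is independent of $K$ and of small $\delta$. Hence $|\rho|\le C\epsilon_1$ for $J$ along the boundary, and also for $J_0$ everywhere. Here and below, $C$ is independent of $K$ and $\delta$.

Interpolate between $J$ and $J_0$ in a thin collar, along geodesics in the space of compatible structures. Along such a geodesic the squared Hilbert–Schmidt norm of $\rho$ has the form $\sum a_{ij}^2e^{-t(s_i+s_j)}$, which is convex. So the bound persists. Extend $J$ arbitrarily over the handles, where $\rho=0$. Moreover,
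$$|\beta|\le C\epsilon_1\delta|X_\phi|=O(\sqrt\delta).$$
This gives (F2) when $\epsilon_1$ and $\delta$ are small.

For (F3), put $\ell=\int|\dot y-\theta R|$ and $T=\int|\theta|$. Fix a small $\ell_0>0$ independent of $\delta$. If $\ell\ge\ell_0$, then (F3) holds for small $\delta$ because $\beta=O(\sqrt\delta)$.

Otherwise we may assume that $y$ meets the support of $\rho$. By (3.1), $p\circ y$ then stays in a small normal coordinate ball disjoint from $U'$. Since the metric is conical, $X_\phi$ has a uniform Lipschitz constant $L$ in such balls. Let $q$ be the maximum of $|X_\phi|$ on $p\circ y$. The loop has length at most $C(\ell+\delta Tq)$. Its velocity integrates to zero, so
$$\delta Tq\le C\ell+CL\delta T(\ell+\delta Tq).$$
For small $\delta$ this gives $\delta Tq\le C\ell$, and hence $T\max|\beta|\le C\epsilon_1\ell$. We now fix $\epsilon_1$, and with it $K$, so that all the bounds $C\epsilon_1$ are at most $\epsilon$.

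**Step 4: capacity.** Let $\mathcal W$ be the non-compact domain $\widehat V\times\{\pi|w|^2\le1\}$ with fixed handles attached along $\Lambda_1$. It is independent of $D$ and $\delta$, and its completion is that of a flexible domain.

We claim that $\sigma(\operatorname{int}\mathcal W)<\infty$. We use a Poisson commuting decomposition, as in [EP]. For large $\phi_1$, the completion contains $\{\phi\ge\phi_1\}\times\{\pi|w|^2\le100\}$. Any Hamiltonian supported in $\operatorname{int}\mathcal W$ is bounded below by another one, $G$, that is a function of $\phi$ and $|w|$ on $\{\phi\ge\phi_1\}$.

Use a cutoff function of $\phi$ to write $G=G_1+G_2$, with $G_1$ supported in a fixed compact set and $G_2$ supported in $\{\phi>2\phi_1\}$. The two functions Poisson commute. By (2.2), $\sigma(G_1)$ is uniformly bounded. The support of $G_2$ can be displaced in the $w$-direction with energy at most 2. Subadditivity proves the claim.

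Finally, $\psi$ identifies $W'$ with the domain bounded by $\psi^*\alpha_\delta$, with thin handles attached along $\Lambda_1$. Let $4\mathcal W$ be the image of $\mathcal W$ under the time $\log4$ Liouville flow. Since $\psi^*\alpha_\delta<4\alpha_\delta$, this domain and the handle cores lie in the interior of $4\mathcal W$. By the Lagrangian neighborhood theorem, $W'$ embeds exactly there once its handles are thin enough. Monotonicity and (2.2) give $c(W')\le4\sigma(\operatorname{int}\mathcal W)=:c_\epsilon$. ∎

### 3.2. Chern numbers of Floer trajectories

A *profile* is a smooth function $h(r)$ with $|h'|,|h''|\le D$ that is

- constant for $r\le2$ and non-increasing on $[2,3]$;
- zero on $[3,4]$;
- non-decreasing on $[4,5]$ and linear afterwards.

It is *standard* if it is convex and vanishes for $r\le4$. Note that $h''=0$ wherever $h'=0$.

We use Hamiltonians $H=h(r)+f$. Here $f$ is a sufficiently $C^2$-small perturbation, supported near the 1-periodic orbits of $h$ and autonomous near the constant ones. We perturb $J$ slightly near the non-constant orbits. The data may depend on $s$ on a bounded interval.

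To *stretch the neck* by $\tau$, push $J$ and the connection forward by the time $-\tau$ Liouville flow. They are then cylindrical on $\{r\ge e^{-\tau}\}$.

The orbits carry parallel trivializations of the determinant bundle. These define their degrees $|x|=\mu_{CZ}(x)$ and the relative Chern number $c_1(u)=\int u^*\rho\in\mathbb Z$ of a solution $u$. Write $E(u)=\int|\partial_su|^2$.

**Lemma 3.3.** *There is an absolute constant $C_2$ with the following property. Suppose that $W$ is $(\epsilon,D)$-flat and $E(u)\le D$. Then*
$$|c_1(u)|\le C_2\epsilon E(u)$$
*in each of these cases:*

- *(i) $u$ is a Floer trajectory in $\widehat W$, with the neck unstretched;*
- *(ii) $f=0$ on $\{r\le2\}$, both ends of $u$ lie in $\{r>2\}$, and $u$ is either a solution in $\widehat W$ with any neck length or a solution with negative punctures in the symplectization.*

*Proof.* We have
$$\rho(\partial_su,\partial_tu)=\rho(\partial_su,J\partial_su)+\rho(\partial_su,X_H).$$
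By (F2), the first term contributes at most $\epsilon E$ in case (i), and over $\{r\ge1\}$ in case (ii).

**The neck in case (ii).** Over $\{r\le1\}$ the curve is holomorphic. The integral of $\alpha$ over any level set of $r$ is at most its integral over $\{r=1\}$, which is at most $E$. The rescaled copy of $W$ therefore contributes at most $\epsilon E$.

In the neck write $u=(a,v)$ with $a=\log r$. Let $q$ be the length of the $\xi$-component of $dv$ applied to a unit vector. Then $v^*d\alpha=q^2\,dA$ and
$$|v^*\rho|\le(\epsilon q^2+|\beta||da|q)\,dA.$$
On a component of a regular level set of $a$, parametrized by arc length, we have $\alpha(\dot v)=|da|$. So (F3) and the Cauchy–Schwarz inequality give
$$\oint|\beta|q\ \le\ \epsilon\,\frac{(\oint q)^2}{\oint|da|}\ \le\ \epsilon\oint\frac{q^2}{|da|}.$$
By the coarea formula, the neck contributes at most $2\epsilon\int v^*d\alpha\le2\epsilon E$.

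**The Hamiltonian term.** Fix $s$, and put $x=u(s,\cdot)$ and $e=\int|\partial_su|^2dt$. It suffices to show that $\int|\rho(\partial_su,X_H)|\,dt\le C\epsilon e$ for an absolute constant $C$. By the maximum principle we may assume that $r\le6$.

Suppose first that $\|X_f(x)\|_{L^2}>\sqrt e$. Since $f$ is small, $x$ is then $C^0$-close to a 1-periodic orbit of $h$. If that orbit is non-constant, $\rho$ vanishes along $x$. If it is constant, $x$ lies in a small chart in which $X_H$ has small Lipschitz constant. With $\bar x$ the mean of $x$,
$$\|\dot x\|^2=\langle\dot x,\dot x-X_H(x)\rangle+\langle\dot x,X_H(x)-X_H(\bar x)\rangle.$$
Wirtinger's inequality gives $\|\dot x\|\le2\sqrt e$. Hence $\|X_H\|\le3\sqrt e$, and (F2) applies.

Now suppose that $\|X_f(x)\|_{L^2}\le\sqrt e$. Then $X_f$ contributes at most $\epsilon e$, and $\int|\dot x-h'R|\le2\sqrt e$. It remains to bound
$$\max|\beta|\cdot\max|h'|\cdot\sqrt e.$$
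If $\sqrt e\ge1/10$, this is at most $10\epsilon e$ by (F2). Otherwise $r$ varies by less than 1 along $x$. So either $h'=0$ along $x$, or $x$ lies in $\{r>1\}$ and $h'$ has constant sign on it. In the latter case $\max|h'|\le\int|h'|+CD\sqrt e$. Now apply (F3) with $\theta=h'$, and (F2). ∎

Fix $m$ close to $n+2$, and $\epsilon$ with $20mC_2\epsilon<1$. Take $D$ large in terms of $n$ and $c_\epsilon$, and let $W$ be the domain given by Proposition 3.2. We choose $m$ and all slopes to avoid periods of Reeb orbits. By integrality,

$$c_1(u)=0\ \text{ for all solutions in Lemma 3.3 with }E(u)\le20m.\tag{3.2}$$

**Corollary 3.4.** $c(W)\le n+1$.

*Proof.* Take a standard profile of slope slightly greater than $c_\epsilon$. The unit, a Morse cycle of degree $n$, is a boundary $dx$.

Let $u$ be a trajectory of index one with non-constant input $y$. By (F1), $E(u)\le6|y|$. If its output has degree $n$, then
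$$|y|=n+1-2c_1(u)\le n+1+12C_2\epsilon|y|.$$
Hence $|y|\le2n+2$, and (3.2) gives $c_1(u)=0$ and $|y|=n+1$. Conversely, (3.2) shows that all index one trajectories with input of degree $n+1$ have output of degree $n$.

So the unit is the boundary of the degree $n+1$ part of $x$. By (F1), this part involves only orbits of period at most $n+1$. ∎

## 4. The boundary grading

Let $X$ be any Liouville filling, with $\lambda|_Y=\alpha$, and let $M$ be a local system on $X$. We use only loops that are contractible in $X$. For $W$ we use the corresponding free homotopy classes and the induced local system. Everything below then applies to $W$ as well as to $X$. Coefficients are in $M$ unless stated otherwise.

### 4.1. Two complexes

Let $H_0$ have a standard profile of slope $2m$. Its Floer complex is $\mathcal S=\mathcal S^0\oplus\mathcal S^+$. Here $\mathcal S^0$ is the Morse subcomplex computing $H^*(X)$, and the quotient $\mathcal S^+$ is generated by the non-constant orbits.

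Let $H\ge H_0$ have the same profile for $r\ge3$. Take it concave on $[2,2.1]$, of slope $-5m$ on $[2.1,2.9]$, and convex for $r\ge2.9$. Its interior value is $A\ge4m$.

The action $rh'-h$ is at most $-A$ for $r\le2.1$, and increases with the slope on the convex part. For $a\in\{-m,0^-,0^+,m,2m\}$, let $F_a$ be generated by the orbits in $\{r\le2.1\}$ and by those of slope less than $a$ in the convex part. These are sublevel complexes for the action. Their homologies are $HF(a)$, and the inclusions induce the continuation maps; see [CFO, §2]. Set
$$\mathcal R=F_{2m}/F_{-m}=\mathcal R^-\oplus\mathcal R^0\oplus\mathcal R^+,$$
split according to the sign of the slope. The generators of $\mathcal R$ have action greater than $-A$, and trajectories between them have energy less than $20m$.

A Reeb orbit of index $\mu$ gives generators of degrees $\mu,\mu+1$ in $\mathcal R^+$ and $-\mu,-\mu+1$ in $\mathcal R^-$. Thus (F1) gives:

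$$\mathcal R^+\text{ lies in degrees }\ge1,\qquad\mathcal R^-\text{ lies in degrees }\le0.\tag{4.1}$$

The subquotient $\mathcal R^0$ is the Morse complex of $[3,4]\times Y$, with $H^j(Y)$ in degree $n-j$. Let
$$\partial:H(\mathcal R^+)\to H(F_{0^+})=H^*(X)$$
be the connecting map. Its composition with restriction to $Y$ is the connecting map to $H(\mathcal R^0)$.

The degrees need not be compatible with $d$, because a trajectory in $X$ has index $|x|-|x'|+2c_1(u)$. Only parity is automatically respected. We say that a chain has degree $\le k$ if all its terms do.

### 4.2. Stretching the neck

We consider three kinds of solution, each of arbitrary index and each with an associated number $\nu$:

- non-constant Floer trajectories between generators of $\mathcal R$, or between generators of $\mathcal S^+$, with $\nu=-1$;
- monotone continuation solutions from $\mathcal S^+$ to $\mathcal R^+$, with $\nu=0$;
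- solutions between generators of $\mathcal S^+$ in the circle of equations that defines the BV operator, with $\nu=1$.

For now we leave the Hamiltonians constant on $\{r\le2\}$.

**Proposition 4.1.** *There is $r_0>0$ such that, for generic data and all sufficiently long necks, every such solution $u$ with input $x$ and output $x'$ satisfies the following.*

- *(a) $|x|-|x'|+\nu\ge0$.*
- *(b) If $|x|-|x'|+\nu<n-2$, then $u$ lies in $\{r>r_0\}$ and $c_1(u)=0$.*
- *(c) Some path joining the two ends of the cylinder is mapped into the symplectization.*

*Proof.* Take solutions $u_k$ with fixed ends and neck lengths tending to infinity. Apply SFT compactness [BEHWZ], as in [BO, CO, La]. The limit consists of a chain of cylinders, with holomorphic buildings attached at punctures.

Every cylinder of the chain lies in the top level and is asymptotic to Hamiltonian orbits at both ends. Otherwise there would be circles $u_k(s_k,\cdot)$ along which $r\to0$ and $\int\lambda\to0$. Their actions would tend to minus the interior value of the Hamiltonian. This is $-A$ for $\mathcal R$, and at most $0$ in the other cases. It is impossible, because action increases with $s$, up to an arbitrarily small error in the BV case, and $x'$ has larger action. For the same reason, the intermediate orbits are generators of the complexes under consideration. This proves (c).

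By the energy bound, the punctures are asymptotic to Reeb orbits $\gamma_i$ of period less than $D$. By (3.2), each top-level cylinder has Chern number zero. These cylinders are regular for generic data. Adding their dimension formulas gives
$$0\le|x|-|x'|+\nu-\sum_i\big(\mu_{CZ}(\gamma_i)+n-3\big).$$
Each summand is at least $n-2$, which proves (a). Under the hypothesis of (b) there are no punctures, so the $u_k$ stay in a compact subset of the symplectization. Then (3.2) gives $c_1(u_k)=0$. ∎

Fix a neck length and an $r_0$ that work for both $X$ and $W$. Now make the remaining constant orbits non-degenerate by small autonomous perturbations, equal for the two fillings on $\{r\ge r_0\}$. By Floer compactness, Proposition 4.1 persists, and so does (3.2) for $\mathcal R$ in $W$. We obtain the following.

- **The differential.** On $\mathcal R$ we have $d=d_0+d'$, where $d_0$ has degree $-1$ and $d'$ lowers degree by at least 3. The differential $d_0$ is the same for $X$ and $W$. For $W$, (3.2) gives $d'=0$.
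- **Continuation.** The map $\mathcal S^+\to\mathcal R^+$ is unitriangular with respect to action and does not raise degree. It is therefore an isomorphism of filtered complexes, and it is compatible with the connecting maps to $H^*(X)$.
- **Cap products.** The cap product with a class in $H^*(X)$ preserves the action filtration and induces the cup product on $HF(0^+)$. It does not raise degree on $\mathcal R^+$, and it strictly lowers degree if the class has positive degree.

**Lemma 4.2.** *$H_k(\mathcal R,d_0)=0$ for $1\le k\le n+1$.*

*Proof.* We work in $W$. Let $x\in\mathcal R_k$ be a cycle. By (F1), we may regard it as an element of $F_m$, and then $dx\in F_{-m}$. By (2.1) and Corollary 3.4, $dx=dw$ for some $w\in F_{0^-}$. For the same reason, the cycle $x-w\in F_m$ bounds in $F_{2m}$. Project to $\mathcal R$ and take the part of degree $k$. By (4.1), $w$ does not contribute. ∎

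Let $\partial_0:H_k(\mathcal R^+,d_0)\to H^{n+1-k}(Y)$ be the connecting map for $d_0$. Then

$$\partial_0\text{ is injective for }2\le k\le n+1.\tag{4.2}$$

Indeed, if $\partial_0x=0$, there is $v\in\mathcal R^0_k$ with $d_0(x+v)\in\mathcal R^-_{k-1}=0$, and Lemma 4.2 applies.

If $x\in\mathcal R^+$ is a $d$-cycle of degree $\le k$ with leading term $x_k$, then

$$(\partial x)|_Y=\partial_0x_k+\text{classes of degree greater than }n+1-k.\tag{4.3}$$

## 5. Cohomology of fillings

### 5.1. Vanishing of symplectic homology

We will use the following observation twice.

**Lemma 5.1.** *If $w\in\mathcal R^0$ is a Morse cocycle whose class extends to $X$, then $dw\in\mathcal R$ has degree $\le-1$.*

*Proof.* The class comes from $H(F_{0^+})$. So $d(w+w^-)=0$ in $\mathcal R$ for some $w^-\in\mathcal R^-$. By (4.1), $dw^-$ has degree $\le-1$. ∎

**Proposition 5.2.** *$SH(X;\mathbb Z)=0$, and $\pi_1(Y)\to\pi_1(X)$ is surjective.*

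*Proof.* Use integer coefficients, and let $e\in\mathcal R^0_n$ represent $1\in H^0(Y)$. Suppose that $e-dx$ has degree $\le j$, where $1\le j\le n$; initially $x=0$ and $j=n$. Its differential $de$ has degree $\le-1$ by Lemma 5.1. So its part of degree $j$ is a $d_0$-cycle. By Lemma 4.2, we can add a chain of degree $j+1$ to $x$ and lower $j$.

We end with a chain $x$ of degree $\le n+1$ such that $e-dx$ has degree $\le0$. Its component $x^+$ is a cycle in $\mathcal R^+$, and $(\partial x^+)|_Y$ is $1$ plus classes of positive degree. So $\partial x^+$ is invertible in $H^*(X)$. It dies in $SH(X)$, which therefore vanishes.

By Proposition 4.1(c), the complex $\mathcal R$ depends functorially on $M|_Y$ alone. Any $v\in H^0(Y;M)$ thus gives a cycle $x^+\otimes v$. The degree zero part of $\partial(x^+\otimes v)$ is a class in $H^0(X;M)$ that restricts to $v$. Apply this to the permutation module on the cosets of the image of $\pi_1(Y)$. The trivial coset is then fixed by $\pi_1(X)$, so the image is the whole group. ∎

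**Lemma 5.3.** *For $1\le k\le n+1$, every class in $H^{\ge n+1-k}(X;M)$ is $\partial x$ for a cycle $x\in\mathcal R^+$ of degree $\le k$.*

*Proof.* The class $\partial x^+$ above is invertible. Capping $x^+$ with suitable classes therefore proves the case $k=n+1$.

In general, write the given class as $\partial x$ with $x$ of degree $\le j$, where $j\le n+1$. If $j>k$, then (4.3) gives $\partial_0x_j=0$. By (4.2), $x_j$ is a $d_0$-boundary in $\mathcal R^+$. Subtracting a $d$-boundary from $x$ lowers $j$. ∎

In particular, $H^{\ge n}(X;M)\subset\partial(\mathcal R^+_1)$. Parity and the properties of the cap product now give

$$H^j(X;M)=0\quad\text{if }j>n\text{ and }j-n\text{ is odd},\tag{5.1}$$

$$c_1(X)\cup H^{\ge n}(X;M)=0.\tag{5.2}$$

### 5.2. Fillings with no cohomology above the middle degree

**Proposition 5.4.** *Suppose that $H^{>n}(X;M)=0$ for all local systems $M$. Then $\partial$ induces an isomorphism $H_1(\mathcal R^+,d_0)\to H^n(X;M)$, and Theorem 1.1(3) holds for $X$.*

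The hypothesis holds for $W$, so the first conclusion applies to $W$ too.

*Proof.* By duality, $H^j(X,Y;M)=0$ for $j<n$. So restriction to $Y$ is bijective in degrees $\le n-2$ and injective in degree $n-1$.

Every $d_0$-cycle in $\mathcal R_2^+$ is a $d$-cycle in $\mathcal R^+$. By Lemma 5.3 and (4.3), the image of $H^{n-1}(X)$ in $H^{n-1}(Y)$ is therefore $\partial_0H_2(\mathcal R^+,d_0)$. This does not depend on the filling.

The same two facts show that $\partial$ maps $H_1(\mathcal R^+,d_0)$ onto $H^n(X)$, and that its composition with restriction is $\partial_0$.

For injectivity, suppose that $y\in\mathcal R_1^+$ and $\partial y=0$. Then $d(y+w)=0$ in $\mathcal R$ for some $w\in\mathcal R^0\oplus\mathcal R^-$ of odd degree. The chain $dy$ has degree $\le0$. So the components $w_j$ with $j\ge3$, which lie in $\mathcal R^0$, are Morse cocycles. Their classes lie in $H^{\le n-3}(Y)$ and hence extend to $X$. By Lemma 5.1, they contribute nothing to the degree zero part of $d(y+w)$. Thus $d_0(y+w_1)=0$. By Lemma 4.2, $y$ is a $d_0$-boundary in $\mathcal R^+$.

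We obtain a graded isomorphism $\Phi:H^*(W)\to H^*(X)$ that commutes with restriction. It is given by $\partial_X\partial_W^{-1}$ in degree $n$.

Now let $M=\mathbb Z$. Since restriction is injective below degree $n$, we need only check products of $a\in H^k(W)$ and $b\in H^{n-k}(W)$ with $1\le k\le n/2$. Note that $k\le n-2$.

Write $b=\partial_Wx$ with $x$ of degree $\le k+1$. By Proposition 4.1(b), all trajectories from $x$ to generators of positive degree lie in $\{r>r_0\}$. This has three consequences.

- The chain $x$ is also a cycle for $X$.
- The difference $\partial_Xx-\Phi b$ lies in $H^n(X)$.
- The chains $a\cap x$ and $\Phi a\cap x$ are the same element of $\mathcal R_1^+$, if we use representatives of $a$ and $\Phi a$ that agree on $\{r>r_0\}$.

Applying $\partial$ gives $\Phi(a\cup b)=\Phi a\cup\Phi b$. ∎

### 5.3. Recovering the integer grading

**Proposition 5.5.** *$H^{>n}(X;M)=0$ for every local system $M$.*

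*Proof.* Let $n=3$. Then $H^4$ vanishes by (5.1), and $H^5(X;M)=H_1(X,Y;M)$ vanishes by Proposition 5.2. Also $H^6=0$, since $X$ has boundary. So assume that $n\ge4$, and work with the complex $\mathcal S$.

**The Cartan formula.** Choose a generic section of $\det T\widehat X$ that induces the given trivializations along the orbits. Let $\Sigma$ be its zero set. We choose the sections for $X$ and $W$ to agree on $\{r\ge r_0\}$. Define three operators:

- $\iota$ is the cap product with $c_1$, which counts trajectories with $u(0,0)\in\Sigma$;
- $\kappa$ counts the same trajectories as $d$, with weight $u\cdot\Sigma=c_1(u)$;
- $\Delta$ is the BV operator.

With suitable signs, there is an operator $\eta$ such that
$$\kappa=\Delta\iota-\iota\Delta+d\eta-\eta d.\tag{5.3}$$
This is the first order term of Seidel's Cartan homotopy formula [Se, §5].

We recall the definition of $\eta$. The BV equations are indexed by a rotation angle $\vartheta\in S^1$, and we take the equation at $\vartheta=0$ to be Floer's equation. In the space of triples $(\vartheta,s,t)$, choose a 2-chain whose boundary consists of the three circles
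$$\{s=-\infty,\ t=0\},\qquad\{s=+\infty,\ t=\vartheta\},\qquad\{\vartheta=0,\ s=0\}.$$
Then $\eta$ counts BV solutions together with a point of this chain at which $u(s,t)\in\Sigma$. In the one-dimensional moduli spaces, the three circles give $\iota\Delta$, $\Delta\iota$ and $\kappa$. Floer breaking gives the other two terms.

The solutions counted by $\eta$ lie in one-dimensional BV moduli spaces. Between constant orbits, the data are autonomous and all solutions are gradient lines. So there are no rigid BV solutions, and the one-dimensional families consist of constant maps, which miss $\Sigma$. Hence $\Delta=\eta=0$ on $\mathcal S^0$.

**Comparison with $W$.** Since $n\ge4$, Proposition 4.1(b) shows that the following are the same for $X$ and $W$:

- the operators $d$ and $\iota$ on $\mathcal S^+_{\le3}$;
- the components $\Delta:\mathcal S_1^+\to\mathcal S_2^+$ and $\eta:\mathcal S_1^+\to\mathcal S_1^+$.

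Moreover, $\Delta$ and $\eta$ have no other components from $\mathcal S_1^+$ to $\mathcal S^+$. We transfer the earlier results from $\mathcal R^+$ to $\mathcal S^+$ by the filtered isomorphism of Section 4.2.

Let $y\in\mathcal S_1^+$. Both $dy$ and $\iota y$ lie in $\mathcal S^0$, so $d\Delta y=\pm\Delta dy=0$. Thus $(\Delta y)^+$ is a cycle of degree 2 that is killed by $\partial$. Apply (4.2) in $W$. This gives $z\in\mathcal S_3^+$ with $(dz)^+=(\Delta y)^+$, an equation that then holds in both fillings.

In either filling, $b=\Delta y-dz$ is a cocycle in $\mathcal S^0$. Applying (5.3) to $y$ gives
$$\kappa y=d(\eta y-\iota z)-\iota b.$$
Put $\Theta=(\eta y-\iota z)^+\in\mathcal S_1^+$, which is independent of the filling. Then
$$[\kappa y]=\partial\Theta-c_1\cup[b].\tag{5.4}$$

An index one trajectory from $y$ to a critical point of Morse index $j$ has Chern number $(n-j)/2$. So if $\partial y=\sum a_j$ with $a_j\in H^j$, then
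$$[\kappa y]=\sum_j\tfrac{n-j}{2}\,a_j.\tag{5.5}$$

In $W$, both $\partial y$ and $\partial\Theta$ have degree $n$. Equations (5.4) and (5.5) therefore give $\partial_W\Theta\in c_1\cup H^{n-2}(W)$. By Lemma 5.3,
$$\partial_W\Theta=\partial_W(\iota z')^+$$
for a cycle $z'\in\mathcal S^+_{\le3}$. By Proposition 5.4 for $W$, the chain $\Theta-(\iota z')^+$ bounds in $\mathcal S^+_{\le3}$. This subcomplex is the same for $X$, so $\partial_X\Theta=c_1\cup\partial_Xz'$. Returning to (5.4), we conclude that
$$[\kappa y]\in c_1\cup H^*(X;M).\tag{5.6}$$

**Conclusion.** Let $a\in H^{n+2k}(X;M)$ with $k\ge1$. By Lemma 5.3, $a=\partial y$ for some $y\in\mathcal S^+_1$. By (5.5), (5.6) and (5.2),
$$ka\in c_1\cup H^{n+2k-2}(X;M)=0.$$

Take $M=\mathbb Z[\pi_1X]$. By (5.1), $H^{n+2k-1}(X;M/kM)=0$. The Bockstein sequence then shows that multiplication by $k$ is injective on $H^{n+2k}(X;M)$. So this group vanishes.

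Together with (5.1) and duality, this gives
$$H_j(X,Y;\mathbb Z[\pi_1X])=0\quad\text{for }j<n.\tag{5.7}$$
The same vanishing follows for every coefficient module. Dualizing again proves the proposition. ∎

*Proof of Theorem 1.1.* Part (1) and the surjectivity in part (2) are Proposition 5.2. Part (3) follows from Propositions 5.4 and 5.5.

By Proposition 5.5 and duality, (5.7) holds for all $n\ge3$. Its case $j=2$ says that the boundary of the universal cover of $X$ has trivial first homology. So the kernel of $\pi_1(Y)\to\pi_1(X)$ is perfect. ∎

## 6. Applications

For Theorem 1.2 and Corollary 1.3, we embed $W$ in $X$ and apply the h-cobordism argument of [BGZ]. When the intersection form is non-zero, $W$ does not fit in a collar of $Y$. We then construct the embedding from a Lagrangian sublattice, in the spirit of Kreck's surgery in odd middle dimension [Kr].

**Lemma 6.1.** *Let $\Gamma$ be a unimodular skew-symmetric lattice of rank $2b$, and let $P$ be a direct summand of rank $b$. Then $P$ and $P^\perp$ have a common Lagrangian complement.*

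*Proof.* A Lagrangian complement to $P$ is automatically a complement to $P^\perp$. We construct one by induction on $b$.

Choose $f\in\Gamma$ that is primitive in both $\Gamma/P$ and $\Gamma/P^\perp$. If $b=1$, this is possible because $P=P^\perp$. If $b\ge2$, each of the two conditions holds on a set of density $1/\zeta(b)>1/2$.

The second condition gives $P+f^\perp=\Gamma$. Let $P'$ be the image of $P\cap f^\perp$ in the unimodular lattice $\Gamma'=f^\perp/\mathbb Zf$. Then $\Gamma'/P'\cong\Gamma/(P+\mathbb Zf)$, which is free of rank $b-1$ by the first condition. Take a Lagrangian complement to $P'$ and pull it back to $f^\perp$. ∎

*Proof of Theorem 1.2.* Let $X$ be a Liouville filling. By Theorem 1.1, it is simply-connected, and $H_3(X)$ and $H_3(W)$ are free of the same rank $b$. Using all constant coefficient groups, we also see that the surjections from $H_2(Y)$ to $H_2(X)$ and to $H_2(W)$ have the same kernel.

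Let $N=X\cup_Y\overline W$. There is an exact sequence
$$0\to H_3(W)\to H_3(N)\to H_3(X,Y)\to0,$$
and another with $X$ and $W$ exchanged. Surjectivity follows from the equality of kernels. Injectivity follows from the equality of the images of $H^2(X)$ and $H^2(W)$ in $H^2(Y)\cong H_3(Y)$.

We have $H_2(N)\cong H_2(X)$. So by duality, the torsion subgroups of $H_3(N)$ and $H_3(X,Y)$ have the same order. The first injects into the second, so they are identified. Thus $H_3(W)$ is a direct summand $P$ of rank $b$ in $H_3(N)/\text{torsion}$. Likewise $H_3(X)$ is a summand of rank $b$, and it equals $P^\perp$.

Lemma 6.1 now gives a subgroup $L$ on which the intersection form vanishes and for which
$$H_3(N)=L\oplus H_3(W)=L\oplus H_3(X).$$

Let $B_j\subset W$ be the co-cores of the 3-handles. Their boundaries are null-homologous in $X$. By the Hurewicz theorem, they bound discs $B_j'$ in $X$. Since $\pi_3(X)\to H_3(X)$ is surjective, we can arrange that $[B_j'-B_j]\in L$.

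The $B_j$ are disjoint, so $B_i'\cdot B_j'=0$ for $i\ne j$. The Whitney trick makes the $B_j'$ embedded and disjoint. The boundary framings extend over them because $\pi_2(SO(3))=0$.

Let $Q\subset W$ be the union of a collar of $Y$ and neighborhoods of the co-cores. We have constructed an embedding $\psi:Q\to X$ that is the identity on $Y$. The complement of $Q$ is a thickened 2-complex, and $W$ is a thickened 3-complex. By general position, the identity of $W$ is isotopic to an embedding $i:W\to Q$.

The embedding $\psi i$ is an isomorphism on $H_2$, because $H_2(Q)$, $H_2(W)$ and $H_2(X)$ are the same quotient of $H_2(Y)$. For $c\in H_3(Q)$ we have $\psi_*c-c\in L$. So on $H_3$, the map $\psi i$ is the projection $H_3(W)\to H_3(X)$ along $L$, which is also an isomorphism. The complement of its image is therefore a simply-connected h-cobordism, and $\psi i$ is isotopic to a diffeomorphism.

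This diffeomorphism preserves $c_1$, since $H^2(Q)\to H^2(Y)$ is injective. Almost complex structures on $W$ are determined up to homotopy by $c_1$. Indeed, $SO(6)/U(3)=\mathbb{CP}^3$, the group $H^2(W)$ is torsion-free, and the difference of first Chern classes is twice the difference class. The last assertion of the theorem follows from the h-principle for flexible domains. ∎

*Proof of Corollary 1.3.* By Theorem 1.1(2) and the hypothesis, $\pi_1(Y)\to\pi_1(X)$ is an isomorphism. Isotope $W$ into a collar of $Y$, and regard this collar as a subset of $X$.

By Theorem 1.1(3), the resulting embedding $W\to X$ induces an isomorphism on cohomology with all local coefficients. It is also an isomorphism on $\pi_1$, so it is a homotopy equivalence. The spine of $W$ has codimension at least 3, so the complement is an h-cobordism. ∎

*Proof of Corollary 1.4.* Let $W$ be an almost Weinstein filling. By [La, §4], the standard almost contact sphere has almost Weinstein fillings $M_i$ with unbounded $b_n(M_i)$. Give $W\natural M_i$ a flexible structure. Its boundary lies in the given almost contact class, and by Theorem 1.1 it determines $b_n(W\natural M_i)$. ∎

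## 7. Open problems

We leave the following questions unresolved.

**Problem 1.** Is every Liouville filling of $\partial W$ diffeomorphic to $W$, at least up to an h-cobordism? Outside Theorem 1.2 and Corollary 1.3, our argument does not determine the homotopy classes of the attaching maps of the $n$-cells. For even $n$, it also does not determine the Chern class $c_{n/2}$.

**Problem 2.** Can the perfect kernel in Theorem 1.1(2) be non-trivial?

**Problem 3.** Does $\partial W$ determine the intersection form of its fillings when $c_1(\xi)$ is not torsion?
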